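\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dis}{dis}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bs}{\mathbf{s}}

\begin{document}

\title[Stability of Mostow rigidity]{On the stability of Mostow rigidity for pinched manifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\geq4$, we prove that a proper homotopy equivalence between finite-volume $n$-manifolds with sectional curvature within $\epsilon$ of $-1$ is homotopic to a map whose distortion on unit balls is at most $\lambda$, outside a set of relative volume $Ce^{-\lambda/(C\epsilon)}$. The constant $C$ depends only on $n$. The proof combines long-time estimates for the Ricci flow with the barycenter method.

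As a consequence, homotopy equivalent closed manifolds of volume at most $V$ are diffeomorphic once $\epsilon\leq c/\log(2+V)$. The exotic manifolds of Farrell and Jones show that this order is optimal.
\end{abstract}

\maketitle

\section{Introduction}
The rigidity theorem of Mostow and Prasad \cite{Mostow,Prasad} states that a finite-volume hyperbolic manifold of dimension at least three is determined by its fundamental group. Lawson and Yau conjectured that, in variable negative curvature, the fundamental group of a closed manifold still determines the diffeomorphism type. The question is already of interest for \emph{$\epsilon$-pinched} manifolds, that is, complete connected manifolds whose sectional curvature satisfies
$$|K+1|\leq\epsilon.$$

Two classical results point in opposite directions. Gromov \cite{Gromov} showed that for $n\geq4$, a closed $\epsilon$-pinched $n$-manifold of volume at most $V$ carries a hyperbolic metric if $\epsilon\leq\epsilon(n,V)$. The conjecture then follows from Mostow's theorem. On the other hand, for every $\epsilon>0$, Farrell and Jones \cite{FJ} constructed $\epsilon$-pinched manifolds that are homeomorphic but not diffeomorphic to hyperbolic ones. Some dependence on the volume is therefore necessary. Gromov's constant comes from a compactness argument and, to our knowledge, the pinching that is actually needed for differentiable rigidity has not been determined.

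The barycenter method of Besson, Courtois, and Gallot \cite{BCG} has led to several stability results. Connell \cite{Connell} and Bessi\`eres, Besson, Courtois, and Gallot \cite{BBCG} obtained diffeomorphisms from almost minimal volume. Butt \cite{Butt} obtained almost isometries from almost equal marked length spectra. Song \cite{Song} proved stability of the entropy inequality after removing a small set, and Mondal and Yau \cite{MY} treated the volume inequality under a scalar curvature bound in dimension three. In these results, the constants depend on the reference manifold or on bounds for its size.

A second line of work deforms pinched metrics toward Einstein metrics. Ye \cite{Ye} used the Ricci flow, with a pinching constant that depends on the manifold. Tian, and later Hamenst\"adt and J\"ackel \cite{HJ}, used integral conditions on the Ricci tensor. Bamler proved stability of the flow on cusped hyperbolic manifolds \cite{BamlerCusps} and, for decaying perturbations, on $\mathbb H^n$ \cite{BamlerSym}. Farrell and Ontaneda \cite{FO} showed that natural maps and the Ricci flow both have limitations under pinching alone.

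In this paper, we prove a stability estimate for Mostow--Prasad rigidity whose constants depend only on the dimension, and we deduce that the threshold for differentiable rigidity has order $1/\log V$. Neither manifold is assumed to carry a hyperbolic metric, so the estimate also applies to the examples of Gromov and Thurston \cite{GT}.

\subsection{Main result}
For a smooth map $f:(M_1,g_1)\to(M_2,g_2)$, define the \emph{distortion} at $x\in M_1$ by
$$\dis_f(x):=\sup_{B(x,1)}|f^*g_2-g_1|_{g_1}.$$
Our estimate has the form of the John--Nirenberg inequality \cite{JN}.

\begin{Th}\label{thm_main}
For every $n\geq4$, there exist $\epsilon_0,C>0$ with the following property. Let $(M_1,g_1)$ and $(M_2,g_2)$ be $\epsilon$-pinched $n$-manifolds of finite volume, where $0<\epsilon\leq\epsilon_0$. Then every proper homotopy equivalence $M_1\to M_2$ is properly homotopic to a smooth map $f$ such that
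$$\vol\{x\in M_1:\dis_f(x)>\lambda\}\leq Ce^{-\lambda/(C\epsilon)}\vol(M_1),\qquad\forall\lambda\in(0,1].$$
\end{Th}

\subsection{Application to differentiable rigidity}
On a closed manifold, the exceptional set is empty as soon as $\lambda$ exceeds a multiple of $\epsilon\log(2+\vol(M_1))$.

\begin{Th}\label{thm_diffeo}
For every $n\geq4$, there exist $c,C>0$ with the following property. Let $(M_1,g_1)$ and $(M_2,g_2)$ be closed $\epsilon$-pinched $n$-manifolds, let $V=\vol(M_1)$, and suppose that
$$0<\epsilon\leq\frac{c}{\log(2+V)}.$$
Then every homotopy equivalence $M_1\to M_2$ is homotopic to a diffeomorphism $f$ with
$$\Vert f^*g_2-g_1\Vert_{C^0}\leq C\epsilon\log(2+V).$$
\end{Th}

Both the conclusion and the hypothesis have the optimal order.

\begin{Th}\label{thm_sharp}
For every $n\geq4$, there exist $c,C>0$ and closed hyperbolic $n$-manifolds $(M_j,g_j)$ with volumes $V_j\to\infty$ such that the following statements hold.
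\begin{enumerate}
\item If $0<\epsilon\leq1/\log V_j$, then $M_j$ has an $\epsilon$-pinched metric $g_j'$ such that $\Vert f^*g_j'-g_j\Vert_{C^0}\geq c\epsilon\log V_j$ for every smooth map $f$ homotopic to the identity.
\item If $n\geq7$ and there is an exotic $n$-sphere, then $M_j$ is homeomorphic but not diffeomorphic to a $(C/\log V_j)$-pinched manifold.
\end{enumerate}
\end{Th}

The injectivity radii of the $M_j$ tend to infinity, so part (1) also shows that the decay in Theorem~\ref{thm_main} cannot be faster than exponential in $\lambda/\epsilon$. Part (2) is the construction of \cite{FJ}, carried out in congruence covers. Our argument does not cover $n=3$.

\subsection{Organization}
Section~\ref{sec_background} fixes notation and collects facts about pinched metrics. Section~\ref{sec_outline} states two propositions and explains how they are used. They are proved in Sections~\ref{sec_flow} and \ref{sec_natural}. Section~\ref{sec_proof} deduces Theorems~\ref{thm_main} and \ref{thm_diffeo}, and Section~\ref{sec_sharp} constructs the examples. Appendices~\ref{app_lemmas} and \ref{app_weighted} contain the auxiliary estimates.

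\section{Background on pinched metrics and Ricci flow}\label{sec_background}
Throughout, $n\geq4$ and $m:=n-1$. The letters $c,C$ denote positive constants depending only on $n$, and further dependence is shown by a subscript. H\"older norms and local estimates are always taken on balls $\tilde B(x,R)$ in the universal cover, so the injectivity radius plays no role in them.

\subsection{The Einstein operator}
Let $Rm_{-1}$ be the algebraic curvature tensor of constant curvature $-1$. A complete metric is \emph{$\delta$-hyperbolic to order $l$} if $|\nabla^j(Rm-Rm_{-1})|\leq\delta$ for $0\leq j\leq l$. Set
$$E(g):=Ric(g)+mg,\qquad \cB h:=\Div h-\tfrac12d\tr h,\qquad L:=\Delta_L+2m,$$
where $\Delta_L=\nabla^*\nabla+\cdots$ is the Lichnerowicz Laplacian. For $|h|\leq\frac12$, we have
\begin{equation}\label{eq_expansion}
2E(g+h)-2E(g)=Lh+\mathcal L_{\cB h}\,g+\Div Q_1+Q_0,
\end{equation}
with $|Q_1|\leq C|h||\nabla h|$ and $|Q_0|\leq C|\nabla h|^2$. Writing $\Delta=-\nabla^*\nabla$, one always has $\tr Lh=(2m-\Delta)\tr h$. For a hyperbolic metric,
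\begin{equation}\label{eq_L}
Lh=-\Delta h-2h+2(\tr h)g,\qquad \cB Lh=(m-\Delta)\cB h.
\end{equation}
Koiso's Bochner formula (\cite{Koiso}, \cite[Chapter 12]{Besse}) gives $L\geq n-2-C\delta$ in $L^2$ on a $\delta$-pinched manifold. Hence, for small $\delta$,
\begin{equation}\label{eq_gap}
\int\langle Lh,h\rangle\geq\frac32\int|h|^2+c\int|\nabla h|^2,\qquad\forall h\in H^1.
\end{equation}

\subsection{Normalized Ricci flow and Ricci-DeTurck flow}
Along the normalized Ricci flow $\partial_tg=-2E(g)$, the tensor $U=Rm-Rm_{-1}$ satisfies $(\partial_t-\Delta)U=g*U+U*U$. Run this flow for a short fixed time. The maximum principle and Shi's estimates \cite{Shi} give the following standard smoothing lemma.

\begin{Lemma}\label{lem_smoothing}
If $g$ is $\epsilon$-pinched and $\epsilon$ is small, there is a metric $\bar g$ with $|\bar g-g|\leq C\epsilon$ that is $C\epsilon$-hyperbolic to order $40$.
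\end{Lemma}

The \emph{normalized Ricci-DeTurck flow} starting at $\bar g$ is
\begin{equation}\label{eq_DRF}
\partial_tg=-2E(g)+\mathcal L_Wg,\qquad W^c=g^{ab}(\Gamma^c_{ab}-\bar\Gamma^c_{ab}),\qquad g(0)=\bar g.
\end{equation}
Its principal part is $g^{ab}\bar\nabla_a\bar\nabla_b$. The difference $k=g-\bar g$ solves
\begin{equation}\label{eq_k}
\partial_tk+Lk=-2E(\bar g)+O(\Vert k\Vert_{C^2}^2),
\end{equation}
where $L$ is the operator of $\bar g$. Suppose that $\bar g$ is $\epsilon$-hyperbolic to order $40$. By standard parabolic theory (see \cite{Shi} and \cite[Section 2]{BamlerSym}), the solution exists as long as $|k|$ stays below a dimensional constant, and
\begin{equation}\label{eq_parabolic}
\sup_{t\leq T}\Vert k(t)\Vert_{C^{22}}\leq C\Big(\epsilon+\sup_{t\leq T}\Vert k(t)\Vert_{C^0}\Big).
\end{equation}

\subsection{Distance functions and volumes}
On a Hadamard manifold $X$, define $\Theta$ by writing the volume form in polar coordinates about $z$ as $\Theta(z,\cdot)\,dr\,d\xi$, where $d\xi$ is the round measure on the unit sphere at $z$. Recall that $\Theta(z,x)=\Theta(x,z)$.

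\begin{Lemma}\label{lem_distance}
Let $X$ be simply connected and $\delta$-hyperbolic to order $20$, with $\delta$ small, and let $r=d(z,\cdot)$. On $\{r\geq1\}$, the tensors
$$\nabla^2r-(g-dr^2)\quad\text{and}\quad d\log\Theta(z,\cdot)-m\,dr,$$
together with their first ten covariant derivatives, are $O(\delta+e^{-r/2})$.
\end{Lemma}

The proof is given in Appendix~\ref{app_lemmas}. If $M$ is $\delta$-pinched and $\phi\geq0$ is a function on $M$, unfolding and Fubini's theorem give
\begin{equation}\label{eq_fubini}
\int_M\Big(\int_{\tilde B(x,R)}\phi\Big)dx=\int_M\phi(y)\vol(\tilde B(y,R))\,dy\leq C_R\int_M\phi.
\end{equation}
Applying this to an indicator function, we obtain, for every closed set $\Omega\subset M$,
\begin{equation}\label{eq_nbhd}
\vol\{d(\cdot,\Omega)\leq R\}\leq C_R\vol\{d(\cdot,\Omega)\leq1\}.
\end{equation}

\section{Tools and outline of the proof}\label{sec_outline}
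\subsection{Two estimates}
The first estimate concerns one manifold at a time.

\begin{Prop}\label{prop_flow}
There exist $c,C>0$ such that the following holds. Let $(M,\bar g)$ have finite volume $V$ and be $\epsilon$-hyperbolic to order $40$, with $\epsilon\leq c$. Then the solution $g=\bar g+k$ of \eqref{eq_DRF} exists on $[0,c/\epsilon]$, and
\begin{gather}
\Vert k(t)\Vert_{C^{22}}\leq C\epsilon(1+t),\label{eq_flow_sup}\\
\Vert\partial_tk(t)\Vert_{L^2}+\Vert E(g(t))\Vert_{L^2}\leq C\epsilon e^{-t}V^{1/2}.\label{eq_flow_L2}
\end{gather}
\end{Prop}

The second compares two manifolds. Its error term involves the Ricci tensors only.

\begin{Prop}\label{prop_rigid}
There exist $\delta,C>0$ such that the following holds. For $i=1,2$, let $(M_i,g_i)$ have finite volume $V_i$ and be $\delta$-hyperbolic to order $20$. Let $q:M_1\to M_2$ be a proper homotopy equivalence, and let
$$\cE>\int_{M_1}|E(g_1)|+\int_{M_2}|E(g_2)|.$$
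Then $|V_1-V_2|\leq C\cE$, and $q$ is properly homotopic to a smooth surjection $f$ with $\int_{M_1}|\Jac f|\leq V_2+C\cE$ and
$$\vol\Big\{x:\sup_{B(x,2)}|f^*g_2-g_1|>\lambda\Big\}\leq C\lambda^{-n-2}\cE,\qquad\forall\lambda\in(0,1].$$
\end{Prop}

\subsection{Obstructions in large volume}
The gap \eqref{eq_gap} has no counterpart in $C^0$. In the coordinates $dr^2+e^{2r}dx^2$ on $\mathbb H^n$, the operator $L$ annihilates $e^{2r}u_{ij}dx^idx^j$ for every constant trace-free matrix $u$. These are the trivial Einstein variations studied in \cite{BamlerCusps}. A direct estimate of the quadratic terms in \eqref{eq_k} therefore reaches only times of order $\epsilon^{-1/2}$. To reach $\epsilon^{-1}$, we use that these variations are tangent to a family of exact solutions.

The barycenter method has a different limitation. Between $\delta$-pinched manifolds, the Jacobian of the natural map may exceed $1$ by a small amount everywhere. If the volume is large, this could compensate for a region of fixed size on which the map is far from an isometry. We have to show that, away from such a region, the excess is a divergence up to an error controlled by $\cE$.

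\subsection{Outline of the proof}
For Proposition~\ref{prop_flow}, we first bound the averages of $|k|^2$ over large spheres in the universal cover, and then recover a pointwise bound from the heat kernel of $\mathbb H^n$. For Proposition~\ref{prop_rigid}, we replace the natural map by a harmonic map away from the set where it loses volume. Estimates with an exponential weight then show that this loss cannot be recovered elsewhere.

To prove Theorem~\ref{thm_main}, we flow both metrics until a time $T$ of order $1/\epsilon$ and apply Proposition~\ref{prop_rigid} with $\cE$ of order $e^{-T}V$. For every $t\leq T$, the metrics move by $O(\epsilon(1+t))$ in $C^0$ before time $t$, and by $O(\epsilon e^{-t})$ in quadratic mean afterwards. This gives the exponential tail.

\section{Long-time estimates for the flow}\label{sec_flow}
In this section, we prove Proposition~\ref{prop_flow}. Suppose that the flow exists on $[0,T]$, where $T\geq1$, and set $\eta:=\sup_{M\times[0,T]}|k|$. In the first two subsections, $\eta$ is small and $\epsilon\leq\eta$, so that $\Vert k\Vert_{C^{22}}\leq C\eta$. We work on the universal cover $(X,\bar g)$, with a base point $o$ and $r=d(o,\cdot)$.

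\subsection{The equation in polar coordinates}
On $\{r\geq1\}$, let $D$ be the metric connection obtained by projecting the Levi-Civita connection $\nabla$ of $\bar g$ to the two summands of $\mathbb R\partial_r\oplus\partial_r^\perp$. We write $D_r$ and $D^\top$ for its radial and tangential parts, $\Div^\top$ for the tangential divergence, and $\Delta^D:=\tr D^2+mD_r$. The indices $i,j$ are tangential.

The model is the metric $dr^2+e^{2r}dx^2$ with the frame $e_i=e^{-r}\partial_i$, $e_n=\partial_r$. This frame is $D$-parallel, and
\begin{equation}\label{eq_model}
\nabla_{e_i}e_n=e_i,\qquad\nabla_{e_i}e_j=-\delta_{ij}e_n,\qquad\nabla_{e_n}=D_r.
\end{equation}
By Lemma~\ref{lem_distance} and the Gauss equation, the tensor $\nabla-D$, the curvature of $D$, and their derivatives differ from their model values by $O(\epsilon+e^{-r/2})$. We may therefore compute in the model. The pointwise formulas of this subsection hold on $X$ up to an error
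\begin{equation}\label{eq_error}
O(\epsilon+\eta e^{-r/2}),
\end{equation}
which we do not display.

Define functions $w,s$, a tangential $1$-form $v$, and a tangential trace-free symmetric tensor $u$ by
$$g=(1+w)dr^2+dr\otimes v+v\otimes dr+e^s\,\frac{\tr e^{-u}}{m}\,e^u.$$
Here tangential tensors are identified with $m\times m$ matrices using $\bar g$. Set
$$h:=w\,dr^2+dr\otimes v+v\otimes dr+s\,\mathrm{Id}+u,\qquad \cD:=|v|+|w|+|s|+|Dh|+|D^2h|.$$
The map $k\mapsto h$ is a smooth pointwise change of variables with $h=k+O(|k|^2)$. Note that $\cD$ does not contain $|u|$.

\begin{Lemma}\label{lem_structure}
The tensor $N:=\partial_th+Lh$ satisfies $|N|\leq C\eta\cD$. Its tangential trace-free part has the form
$$N_u=(g^{ij}-\delta^{ij})D_iD_ju+\Pi(u)D^\top v+O(\cD^2),$$
where $\Pi$ is a smooth family of linear maps with $\Pi(0)=0$.
\end{Lemma}

\begin{proof}
In the model, \eqref{eq_DRF} reads $\partial_th=g^{ab}D_aD_bh+\Phi(h,Dh)$, with $\Phi$ a smooth function of the components. For a constant matrix $G$, the metric $dr^2+e^{2r}G_{ij}dx^idx^j$ is hyperbolic and has $W=(\tr G^{-1}-m)\partial_r$. Our parametrization gives $\tr G^{-1}=me^{-s}$. Thus $\Phi$ vanishes whenever $(v,w,s,Dh)=0$, for every $u$. The linearization of the equation at $h=0$ is $\partial_th=-Lh$, so $|N|\leq C\eta\cD$.

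Next, expand the component $\Phi_u$ to first order in $(v,w,s,Dh)$, keeping $u$ fixed. The reflection $x\mapsto-x$ fixes $u$ and $\Phi_u$. It changes the signs of $v$, $D_rv$, and $D^\top(u,w,s)$, so these variables do not occur at first order.

To find the coefficients of $w$, $s$, and $D_r(u,w,s)$, it suffices to consider metrics $(1+w(r))dr^2+\gamma_{ij}(r)dx^idx^j$. Their tangential Ricci endomorphism is $-\frac12\Div_g(\gamma^{-1}d\gamma)$. Adding the DeTurck term gives
$$\gamma^{-1}\partial_t\gamma=g^{ab}\nabla_a(\gamma^{-1}\partial_b\gamma)-2m\,\mathrm{Id},$$
where $\gamma$ is treated as a matrix of functions. The trace-free part of this equation is the same equation for $e^u$, without the last term. Hence
$$\partial_tu=(1+w)^{-1}u''+me^{-s}u'+O(|u'|^2).$$
It follows that $\Phi_u$ equals $mD_ru$, plus a term linear in $D^\top v$, plus $O(\cD^2)$. Finally, $g^{an}-\delta^{an}=O(|v|+|w|)$ for every index $a$. Subtracting the linear part proves the lemma.
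\end{proof}

Set $\mathcal G:=|\cB h|+|\tr h|+|\nabla\tr h|$. Using \eqref{eq_L}, \eqref{eq_model}, and $ms=\tr h-w$, we write the equation $\partial_th+Lh=N$ in components:
\begin{equation}\label{eq_system}
\begin{aligned}
(\partial_t-\Delta^D)u&=4(\operatorname{sym}D^\top v)^\circ+N_u,\\
(\partial_t-\Delta^D)v&=-nv-2\Div^\top u+\tfrac{2n}{m}D^\top w+O(|N|+\mathcal G),\\
(\partial_t-\Delta^D)w&=-2mw-4\Div^\top v+O(|N|).
\end{aligned}
\end{equation}
Here $\circ$ denotes the trace-free part. The two components of $\Div h$ give
\begin{equation}\label{eq_constraints}
\begin{aligned}
-\Div^\top u&=(D_r+n)v-\tfrac1mD^\top w+O(\mathcal G),\\
-\Div^\top v&=(D_r+n)w+O(\mathcal G).
\end{aligned}
\end{equation}

\subsection{Averages over spheres}
Koch and Lamm \cite{KL} control bounded perturbations of the Euclidean metric through a space-time $L^2$ norm of the derivative. We use a weighted norm of $\cD$ for the same purpose.

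\begin{Lemma}\label{lem_shell}
There exists $\sigma=\sigma(n)>0$ such that, for all $t_0\in[0,T]$ and $R\geq2$,
$$\int_R^{R+1}\!\!\int|k(t_0)|^2\,d\xi\,dr\leq C\cR,\qquad\text{where }\ \cR:=\epsilon T\eta+e^{-\sigma R}\eta^2.$$
\end{Lemma}

\begin{proof}
Let $\sigma\in(0,\frac14)$ be chosen later. Let $p(r,t)$ solve the backward equation
$$\partial_tp+p''-mp'=0\quad\text{on }\mathbb R\times[0,t_0],\qquad p(r,t_0)=e^{-\sigma|r-R|}.$$
It is the convolution of its final value with a translated Gaussian. Therefore
\begin{equation}\label{eq_p}
|p'|\leq\sigma p,\qquad\int p\,dr=2/\sigma,\qquad p\leq e^{\sigma(r-R)-\sigma(t_0-t)}.
\end{equation}
Let $(\cdot,\cdot)$ and $\Vert\cdot\Vert$ refer to the measure $p\,d\xi\,dr\,dt$ on $\{r\geq1\}\times[0,t_0]$, and set $I_\phi:=\frac12\int_{r\geq1}|\phi(t_0)|^2p(r,t_0)\,d\xi\,dr$. We write $A\preceq B$ if
$$A\leq B+C(\eta+\sigma)\Vert\cD\Vert^2+C_\sigma\cR,$$
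and $A\approx B$ if also $B\preceq A$.

By \eqref{eq_p}, the error \eqref{eq_error} paired with a term of size $O(\eta)$ contributes at most $C_\sigma\cR$. So do the boundary terms at $r=1$. By Lemma~\ref{lem_distance}, tangential integration by parts is valid up to an error of the same size. Since $h(0)=0$, each tensor $\phi$ considered below satisfies
\begin{equation}\label{eq_energy}
\big((\partial_t-\Delta^D)\phi,\phi\big)=I_\phi+\Vert D\phi\Vert^2+O(C_\sigma\cR).
\end{equation}
The same identity holds with $\Delta$ and $\nabla$ in place of $\Delta^D$ and $D$.

\smallskip
\textit{Step 1: the nonlinear and gauge terms.}
By \eqref{eq_L},
$$(\partial_t-\Delta+2m)\tr h=\tr N,\qquad(\partial_t-\Delta+m)\cB h=\cB N+O(\epsilon\eta).$$
Pair these equations with $\tr h$ and $\cB h$, and integrate $\cB N$ by parts once. This gives
\begin{equation}\label{eq_G}
I_{\tr h}+\Vert\mathcal G\Vert^2\leq C\Vert N\Vert^2+C_\sigma\cR\leq C\eta^2\Vert\cD\Vert^2+C_\sigma\cR.
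\end{equation}
By the Cauchy--Schwarz inequality, $(|N|+\mathcal G,\cD)\approx0$. We also have $(N_u,u)\approx0$. Indeed, after one tangential integration by parts, each of the first two terms of $N_u$ in Lemma~\ref{lem_structure} contributes an integrand $O(\eta\cD^2)$.

\smallskip
\textit{Step 2: the components $v$ and $w$.}
Since $|p'|\leq\sigma p$, we have $(D_rv,v)\approx(D_rw,w)\approx0$. Set $\alpha:=-(\Div^\top u,v)$. Then \eqref{eq_constraints} gives
$$(D^\top w,v)\approx-(w,\Div^\top v)\approx n\Vert w\Vert^2,\qquad\alpha\approx n\Vert v\Vert^2-\tfrac nm\Vert w\Vert^2.$$
Substituting \eqref{eq_system} into \eqref{eq_energy}, we obtain
\begin{equation}\label{eq_energies}
\begin{aligned}
I_u+\Vert Du\Vert^2&\approx4\alpha,\\
I_v+\Vert Dv\Vert^2&\approx n\Vert v\Vert^2+2n\Vert w\Vert^2,\\
I_w+\Vert Dw\Vert^2&\approx(4n-2m)\Vert w\Vert^2.
\end{aligned}
\end{equation}
Commuting tangential derivatives gives $\Vert Dv\Vert^2\succeq\Vert\Div^\top v\Vert^2$. Moreover,
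$$\Vert\Div^\top v\Vert^2\geq-2n(w,\Div^\top v)-n^2\Vert w\Vert^2\approx n^2\Vert w\Vert^2.$$
Thus the second line of \eqref{eq_energies} implies
\begin{equation}\label{eq_wv}
(n-2)\Vert w\Vert^2\preceq\Vert v\Vert^2.
\end{equation}

Next, let $Z_{ijl}=D_iu_{jl}-D_ju_{il}$. Then $\frac12\Vert Z\Vert^2\approx\Vert D^\top u\Vert^2-\Vert\Div^\top u\Vert^2$. As $u$ is trace-free, $(\Div^\top u)_j=\sum_{i\neq j}Z_{iji}$, so $|\Div^\top u|^2\leq\frac{m-1}2|Z|^2$. With $\nu:=\frac{nm}{m-1}$, it follows that
$$4\alpha\succeq\tfrac m{m-1}\Vert\Div^\top u\Vert^2\geq\nu\,(2\alpha-n\Vert v\Vert^2).$$
Inserting the value of $\alpha$ gives $(\nu-4)\Vert v\Vert^2\preceq\frac{2\nu-4}m\Vert w\Vert^2$. Since $\nu\geq6$, this and \eqref{eq_wv} yield
$$\Vert v\Vert^2\preceq\frac4m\Vert w\Vert^2\preceq\frac{4}{(n-1)(n-2)}\Vert v\Vert^2\leq\frac23\Vert v\Vert^2.$$
The last inequality is where $n\geq4$ is needed. We conclude that $\Vert v\Vert^2\approx\Vert w\Vert^2\approx0$.

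\smallskip
\textit{Step 3: absorption.}
Set $\cD_1:=|v|+|w|+|s|+|Dh|$. By \eqref{eq_G} and \eqref{eq_energies}, we have $I_h+\Vert\cD_1\Vert^2\preceq0$. Now differentiate the equation $(\partial_t-\Delta^D)h=O(\cD_1)+N$ and pair it with $Dh$. The commutator $[D,\Delta^D]h$ is $O(|Dh|+|D^2h|)$. One integration by parts on the right-hand side gives
$$\Vert D^2h\Vert^2\leq C\Vert\cD_1\Vert^2+C\Vert N\Vert^2+C_\sigma\cR\preceq0.$$
Altogether,
$$I_h+\Vert\cD\Vert^2\leq C(\eta+\sigma)\Vert\cD\Vert^2+C_\sigma\cR.$$
The norm $\Vert\cD\Vert$ is finite. For small $\sigma$ and $\eta$, we get $I_h\leq C_\sigma\cR$, which proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_flow}}
We need a heat kernel bound of the type established by Bamler \cite{BamlerSym}. A short proof of the case used here is included in Appendix~\ref{app_lemmas}.

\begin{Lemma}\label{lem_kernel}
Let $K_t$ be the heat kernel of $L$ on $\mathbb H^n$ with pole $o$. Then $|K_t|$ is radial, and $\Vert K_t\Vert_{L^1}\leq C$ and $\Vert K_t\Vert_{L^2}\leq Ce^{-t}$ for $t\geq1$.
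\end{Lemma}

We claim that there exist $\eta_0,C_0>0$, depending only on $n$, such that
\begin{equation}\label{eq_claim}
\eta\leq\eta_0\quad\Longrightarrow\quad\eta\leq C_0\epsilon T.
\end{equation}
Otherwise, there is a sequence of flows with $\eta_j\to0$ and $\epsilon_jT_j/\eta_j\to0$. Choose $(o_j,t_j)$ with $|k_j(o_j,t_j)|\geq\eta_j/2$, and extend $k_j$ by zero to negative times. The pointed universal covers converge to $(\mathbb H^n,o)$. By \eqref{eq_k} and \eqref{eq_parabolic}, a subsequence of $k_j(\cdot,t_j+t)/\eta_j$ converges to a solution of
$$\partial_tk_\infty+Lk_\infty=0\quad\text{on }\mathbb H^n\times(-\infty,0].$$
This solution is bounded in $C^1$, and $|k_\infty(o,0)|\geq\frac12$.

By Lemma~\ref{lem_shell} and the gradient bound, the mean of $|k_\infty(t)|$ over the sphere of radius $r$ about $o$ is at most $Ce^{-cr}$, for all $t$. Bounded solutions are represented by the heat kernel, so Lemma~\ref{lem_kernel} gives
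$$\tfrac12\leq\int|K_t||k_\infty(-t)|\leq C_Re^{-t}+Ce^{-cR}.$$
Letting $t\to\infty$ and then $R\to\infty$ gives a contradiction. This proves \eqref{eq_claim}.

For small $\epsilon$, the flow exists on $[0,1]$ with $|k|\leq C\epsilon$. By \eqref{eq_claim} and continuity, it extends to $[0,c/\epsilon]$, and \eqref{eq_flow_sup} follows from \eqref{eq_parabolic}.

It remains to prove \eqref{eq_flow_L2}. The tensor $\dot k=\partial_tk$ has initial value $-2E(\bar g)$ and satisfies
\begin{equation}\label{eq_kdot}
\partial_t\dot k+L\dot k=a_2*\nabla^2\dot k+a_1*\nabla\dot k+a_0*\dot k,\qquad\Vert a_i\Vert_{C^1}\leq C\Vert k\Vert_{C^3}.
\end{equation}
After decreasing $c$, \eqref{eq_gap} gives $\frac d{dt}\Vert\dot k\Vert_{L^2}^2\leq-2\Vert\dot k\Vert_{L^2}^2$. To estimate $E$, pass to the normalized Ricci flow, which differs from $g(t)$ by diffeomorphisms. There $\partial_tE=-L_{g(t)}E$, by \eqref{eq_expansion} and the Bianchi identity. The metrics remain pinched, so \eqref{eq_gap} gives the same differential inequality for $\int|E|^2$. \qed

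\section{Natural maps}\label{sec_natural}
In this section, we prove Proposition~\ref{prop_rigid}. Let $X_i$ be the universal cover of $M_i$. Maps and their lifts are denoted by the same letter. We write $\kappa$ for positive quantities that depend only on $n$ and $\delta$ and tend to $0$ with $\delta$.

\subsection{Construction and local estimates}
We use a version of the map of \cite{BCG} with finite range. Fix $\ell\geq\max\{1/\delta,V_1/\cE\}$ and $\varphi\in C_c^\infty((1,2))$ with $\vol(S^{n-1})\int\varphi^2=1$. Let $\mu=\sqrt{1-\delta}$. For $x,z\in X_1$ and $y\in X_2$, set
$$P(x,z):=\frac{\varphi(d(x,z)/\ell)^2}{\ell\,\Theta(x,z)},\qquad\rho_z(y):=\frac1\mu\log\cosh\big(\mu\,d(y,q(z))\big).$$
Let $a=a_x(z)$ be the unit vector at $x$ pointing to $z$, and let $b=b_y(z):=-\nabla\rho_z(y)$. Then $P(x,z)dz$ is a probability measure under which $a$ is uniformly distributed. By Hessian comparison,
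\begin{equation}\label{eq_convex}
|b|<1,\qquad\nabla^2\rho_z\geq\mu(g_2-b\otimes b).
\end{equation}

Define $F(x)$ as the unique minimizer of $y\mapsto\int\rho_z(y)P(x,z)dz$. The map $F$ is smooth and equivariant. The point $F(x)$ lies in every closed convex set that contains $q(B(x,2\ell))$. The ends of $M_2$ have arbitrarily small neighborhoods covered by disjoint horoballs \cite{Eberlein}, so the geodesic homotopy from $q$ to $F$ is proper. In particular, $F:M_1\to M_2$ has degree one modulo $2$ and is surjective.

We measure the deviation from an isometry by
$$\theta(x)^2:=\inf_{y,I}\int\big(1-\langle Ia_x(z),b_y(z)\rangle\big)P(x,z)\,dz,$$
where $y\in X_2$ and $I:T_xX_1\to T_yX_2$ is a linear isometry.

\begin{Lemma}\label{lem_jacobian}
We have $|\Jac F|\leq1+\kappa$. For every $\eta>0$, there exists $c_\eta>0$ such that, when $\delta$ is small enough, $|\Jac F(x)|\geq1-c_\eta$ implies $\theta(x)\leq\eta$.
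\end{Lemma}

\begin{proof}
At $y=F(x)$, set
$$\mathsf H=\int b\otimes b\,P\,dz,\qquad\mathsf K=\int\nabla^2\rho_z\,P\,dz,\qquad\mathsf A=\int b\otimes\nabla_xP\,dz.$$
Differentiating $\int bP\,dz=0$ gives $\mathsf K\circ dF=\mathsf A$, and \eqref{eq_convex} gives $\mathsf K\geq\mu(\mathrm{Id}-\mathsf H)$. By Lemma~\ref{lem_distance}, $\int|\nabla_x\log P-ma|^2P\,dz\leq\kappa$. The Cauchy--Schwarz inequality then gives $\mathsf A\mathsf A^*\leq(m^2/n+\kappa)\mathsf H$. Hence
$$|\Jac F|\leq(1+\kappa)\Big(\frac m{\sqrt n}\Big)^n\frac{(\det\mathsf H)^{1/2}}{\det(\mathrm{Id}-\mathsf H)}.$$
For $n\geq3$ and positive definite $\mathsf H$ of trace one, \cite[Appendix B]{BCG} shows that
$$\Big(\frac m{\sqrt n}\Big)^n\frac{(\det\mathsf H)^{1/2}}{\det(\mathrm{Id}-\mathsf H)}\leq1-c\,|\mathsf H-\tfrac1n\mathrm{Id}|^2.$$
Applying this to $\mathsf H/\tr\mathsf H$ and using $\tr\mathsf H<1$ proves the first assertion.

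If $|\Jac F(x)|$ is close to $1$, the same inequalities force $\mathsf H$ to be close to $\frac1n\mathrm{Id}$. Then $\frac nm\mathsf A$ has operator norm at most $1+o(1)$ and determinant at least $1-o(1)$ in absolute value. It is therefore close to an isometry $I$. Finally, $\int\langle Ia,b\rangle P\,dz=\frac1m\tr(I^{-1}\mathsf A)+O(\kappa)$ is close to $1$.
\end{proof}

The next lemma says that $F$ is harmonic to first order. In the hyperbolic case, this reflects a known property of the invariant extension of boundary vector fields, see \cite{Reimann}. We write $\tau$ for the tension field.

\begin{Lemma}\label{lem_local}
If $\theta=\theta(x)$ and $\delta$ are sufficiently small, then
$$\Vert F^*g_2-g_1\Vert_{C^4(B(x,2))}\leq C(\theta+\kappa),\qquad|\tau(F)(x)|\leq C(\theta^2+\kappa).$$
\end{Lemma}

\begin{proof}
Choose $(y,I)$ realizing $\theta^2$ up to $\delta$. Use $I$ and normal coordinates to identify the balls of radius $3$ about $x$ and $y$ with the same ball in $\mathbb H^n$. Both metrics are then $\kappa$-close to the hyperbolic metric in $C^8$. In hyperboloid coordinates $(\zeta_0,\zeta)$, set
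$$\beta_b:=\log(\zeta_0-\langle b,\zeta\rangle),\qquad|b|\leq1.$$
This function depends smoothly on $b$, and it is a Busemann function when $|b|=1$. By comparison and the derivative bounds of Lemma~\ref{lem_distance}, $\rho_z-\rho_z(y)$ is $\kappa$-close to $\beta_b$ in $C^8$. Likewise, $P(\cdot,z)-P(x,z)e^{-m\beta_a}$ has a $C^7$ norm whose integral in $z$ is at most $\kappa$.

Set $e:=b-\langle a,b\rangle a$. Then $b-a=e-(1-\langle a,b\rangle)a$ and $|b-a|^2\leq2(1-\langle a,b\rangle)$. Taylor expansion in $b$ turns the equation defining $y'=F(x')$ into
$$\int e^{-m\beta_a(x')}\big(\nabla\beta_a+\nabla\partial_e\beta_a\big)(y')\,P(x,z)\,dz=O(\theta^2+\kappa)\quad\text{in }C^6.$$
Here $\partial_e$ is the derivative with respect to the parameter. The function $e^{-m\beta_a}$ is the Poisson kernel. Thus the first term of the integral vanishes at $y'=x'$, where its derivative in $y'$ is $\frac mn\mathrm{Id}$. The second term is $O(\theta)$. By the implicit function theorem and uniqueness of the critical point, $F=\exp Y+O(\theta^2+\kappa)$ in $C^5(B(x,2))$, where
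$$Y=-\frac nm\int e^{-m\beta_a}\nabla\partial_e\beta_a\,P(x,z)\,dz=O(\theta).$$
This proves the first estimate.

For the second, it suffices to check that each integrand solves the linearized harmonic map equation at the identity. Choose upper half-space coordinates $(x_1,\dots,x_m,t)$ with $a$ at infinity, so that $e^{-\beta_a}=t$ and $\partial_e\beta_a$ is a multiple of $x_1$. The integrand is then a multiple of $t^{n+1}\partial_1$. For a field $\phi(t)\partial_1$, the linearized equation is $t\phi''-n\phi'=0$, which $\phi=t^{n+1}$ satisfies.
\end{proof}

\subsection{Harmonic replacement}
We choose three parameters in order: a small $\eta$, a large $R\geq5$, and finally $\delta$. All depend only on $n$, and we require $\delta,\kappa\leq\eta$. Define
$$\Omega:=\{|\Jac F|\leq1-c_\eta\}\subset M_1,\qquad r:=d(\cdot,\Omega),$$
$$\bb:=\vol\{r\leq1\},\qquad\bs:=\int_{M_1}|\Jac F|-V_2=\int_{M_2}(\#F^{-1}(y)-1)\,dy\geq0.$$
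If $\Omega$ is empty, then $r\equiv\infty$ and $\bb=0$. Outside $\Omega$, we have $\theta\leq\eta$. Apply Lemmas~\ref{lem_jacobian} and \ref{lem_local} with a second parameter $\eta'\ll c_\eta$. They show that a point where $|\Jac F|\geq1-c_{\eta'}$ has distance at least $2$ from $\Omega$. Hence, with $c_1:=c_{\eta'}$,
\begin{equation}\label{eq_loss}
|\Jac F|\leq1-c_1\quad\text{on }\{r\leq1\}.
\end{equation}

Let $\chi_0$ be a smooth cutoff with derivatives bounded in terms of $n$, equal to $0$ on $\{r\leq1\}$ and to $1$ on $\{r\geq2\}$. Set
$$\hat g:=g_1+\chi_0(F^*g_2-g_1).$$
By Lemma~\ref{lem_local}, $\Vert\hat g-g_1\Vert_{C^4}\leq C\eta$, and the tension field $\tau_0$ of the identity $(M_1,g_1)\to(M_1,\hat g)$ satisfies
\begin{equation}\label{eq_tau}
|\tau_0|\leq C(\kappa+\theta^2+\mathbf 1_{\{r\leq2\}}).
\end{equation}
A map $\psi=\exp Y:(M_1,g_1)\to(M_1,\hat g)$ is harmonic exactly when
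\begin{equation}\label{eq_Y}
(m-\Delta)Y=\tau_0+\mathcal N(x,Y,\nabla Y).
\end{equation}
Here $\mathcal N(x,0,0)=0$, and the derivatives of $\mathcal N$ in its last two arguments are $O(\eta+|Y|+|\nabla Y|)$. By the maximum principle and Schauder estimates, $m-\Delta:C^{3,1/2}\to C^{1,1/2}$ has an inverse bounded in terms of $n$. The contraction principle gives a solution with $\Vert Y\Vert_{C^3}\leq C\eta$. The resulting map $\psi$ is a smooth diffeomorphism, properly homotopic to the identity. Set
$$f:=F\circ\psi,\qquad h:=\psi^*\hat g-g_1.$$
Then $\Vert h\Vert_{C^2}\leq C\eta$, and $f^*g_2=g_1+h$ on $\{r\geq3\}$. Harmonicity of $\psi$ is equivalent to $\cB h=0$.

The function $|E(g_1+h)-E(g_1)|$ is bounded by $C$. By the area formula and $|E(g_2)|\leq C\delta$, its integral over $\{r\geq3\}$ is at most $C\cE'$, where
$$\cE':=\cE+\delta\bs.$$
Apply Proposition~\ref{prop_weighted} with the weight $e^{\sigma\min(r,R')}$, and use \eqref{eq_nbhd}. We obtain
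\begin{equation}\label{eq_tail}
\int_{\{r\geq R'\}}\big(|h|^2+|\nabla h|^2+|\tr h|\big)\leq C(e^{-\sigma R'}\bb+\cE'),\qquad\forall R'\geq0.
\end{equation}

\subsection{Comparison of the two maps}
We have no Lipschitz bound for $q$ in terms of $n$. Instead, we compare $f$ with $q$ through convexity along geodesics.

\begin{Lemma}\label{lem_theta}
We have $\int_{M_1}\theta^2\leq C(\bb+\cE')$.
\end{Lemma}

\begin{proof}
For $r(x)\geq3$, set $e:=df(a)/|df(a)|$ and $\mathsf c(x,z):=\langle e,b_{f(x)}(z)\rangle$. Let $x$ move toward $z$ at unit speed. The covariant derivative of $e$ is orthogonal to $e$ and has norm at most $C|\nabla h|$. Hence \eqref{eq_convex} gives
$$\dot{\mathsf c}\leq-\mu|df(a)|(1-\mathsf c^2)+C|\nabla h|\sqrt{1-\mathsf c^2}\leq-\tfrac12(1-\mathsf c^2)+C|\nabla h|^2.$$
In the coordinates $(a,s)$, where $s=d(x,z)$, the measure $P\,dz\,dx$ is the product of the Liouville measure and $\ell^{-1}\varphi(s/\ell)^2ds$. The motion is the geodesic flow in $a$ and a translation in $s$. Multiply the inequality by a $1$-Lipschitz cutoff that is $0$ on $\{r\leq3\}$ and $1$ on $\{r\geq4\}$, and integrate by parts. Using \eqref{eq_nbhd}, \eqref{eq_tail}, and $V_1/\ell\leq\cE$, we get
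\begin{equation}\label{eq_sine}
\int_{\{r\geq4\}}\int(1-\mathsf c^2)P\,dz\,dx\leq C(\bb+\cE').
\end{equation}

This does not yet exclude values of $\mathsf c$ near $-1$. We claim that there exists $c_2=c_2(n)>0$ such that, if $\eta,\delta$ are small, $r(x)\geq5$, $d(x,z)\geq\ell$, and $\mathsf c(x,z)\leq0$, then
$$\int_{\tilde B(x,1)}(1-\mathsf c(x',z)^2)\,dx'\geq c_2.$$
Otherwise, take a limit in which $\eta$, $\delta$, and the integral tend to $0$. The map $f$ converges to an isometry of hyperbolic unit balls. In the notation of Lemma~\ref{lem_local}, we obtain $\langle\nabla\beta_a,\nabla\beta_b\rangle\equiv-1$ on the ball, for some $|a|=1\geq|b|$. Thus $\beta_a+\beta_b$ is constant. This contradicts $\Delta\beta_a,\Delta\beta_b\geq m$.

For $x'\in\tilde B(x,1)$, we have $P(x,z)\leq CP(x',z)$ up to an error whose integral in $z$ is $O(1/\ell)$. By the claim, \eqref{eq_fubini}, and \eqref{eq_sine}, the set $\{r\geq5,\ \mathsf c\leq0\}$ has $P\,dz\,dx$-measure at most $C(\bb+\cE')$. Where $\mathsf c\geq0$, we have $1-\mathsf c\leq1-\mathsf c^2$. Therefore
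$$\int_{\{r\geq5\}}\int(1-\mathsf c)P\,dz\,dx\leq C(\bb+\cE').$$
Finally, take $y=f(x)$ and let $I$ be the isometric factor of $df_x$. Then $|Ia-e|\leq C|h|$, so $1-\langle Ia,b\rangle\leq2(1-\mathsf c)+C|h|^2$. The lemma follows from \eqref{eq_tail}, together with $\theta^2\leq2$ on $\{r\leq5\}$.
\end{proof}

Now regard \eqref{eq_Y} as a linear equation for $Y$ whose lower-order coefficients are $O(\eta)$. By Kato's inequality, local elliptic estimates, and \eqref{eq_fubini}, the operators $(m-\Delta)^{-1}$ and $\nabla(m-\Delta)^{-1}$ are bounded on $L^1(M_1)$ and on $L^\infty(M_1)$ in terms of $n$. Split $\tau_0$ according to \eqref{eq_tau}. A Neumann series and Lemma~\ref{lem_theta} give $Y=Y_1+Y_\infty$, with $\Vert Y_1\Vert_{L^1}\leq C(\bb+\cE')$ and $\Vert Y_\infty\Vert_{L^\infty}\leq C\kappa$. By \eqref{eq_nbhd},
\begin{equation}\label{eq_flux}
\int_{\{r\leq2R+2\}}|Y|\leq C(\bb+\cE')+C_R\kappa\bb.
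\end{equation}

\subsection{Proof of Proposition~\ref{prop_rigid}}
Let $\chi:M_1\to[0,1]$ be $(1/R)$-Lipschitz, equal to $1$ on $\{r\leq R+1\}$ and to $0$ on $\{r\geq2R+1\}$. By Lemma~\ref{lem_jacobian}, \eqref{eq_loss}, and \eqref{eq_nbhd},
$$\int\chi(1-|\Jac F|)\geq(c_1-C_R\kappa)\bb.$$
On the support of $1-\chi$, we have $F^*g_2=\hat g$. Changing variables by $\psi$ gives
\begin{align*}
\int(1-\chi)(|\Jac F|-1)&=\int(1-\chi\circ\psi)\,d\!\vol_{g_1+h}-\int(1-\chi)\,d\!\vol_{g_1}\\
&\leq C\int_{\{r\geq R\}}(|\tr h|+|h|^2)+\frac1R\int_{\{r\leq2R+2\}}|Y|.
\end{align*}
Combining these inequalities with \eqref{eq_tail} and \eqref{eq_flux}, we obtain
$$V_1-V_2=\bs+\int(1-|\Jac F|)\geq(1-C\delta)\bs+\Big(c_1-\frac CR-C_R\kappa\Big)\bb-C\cE.$$
Choose $R$ large and then $\delta$ small. This gives
\begin{equation}\label{eq_volume}
\bs+c_1\bb\leq2(V_1-V_2)+C\cE.
\end{equation}
In particular, $V_2-V_1\leq C\cE$. The same argument for a proper homotopy inverse of $q$ gives $V_1-V_2\leq C\cE$. Returning to \eqref{eq_volume}, we find $\bs+\bb\leq C\cE$. Hence $\int|\Jac f|=V_2+\bs\leq V_2+C\cE$, and \eqref{eq_tail} gives $\int|h|^2\leq C\cE$.

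The set $\{r\leq5\}$ has volume at most $C\cE$. If $r(x)>5$ and $|f^*g_2-g_1|>\lambda$ somewhere on $B(x,2)$, then $\int_{\tilde B(x,3)}|h|^2\geq c\lambda^{n+2}$, because $|\nabla h|\leq1$. The last assertion of the proposition now follows from \eqref{eq_fubini}. \qed

\section{Proofs of Theorems~\ref{thm_main} and \ref{thm_diffeo}}\label{sec_proof}
\subsection{Proof of Theorem~\ref{thm_main}}
Replace $g_i$ by the metric $\bar g_i$ of Lemma~\ref{lem_smoothing}, and let $\bar g_i+k_i(t)$ solve \eqref{eq_DRF}. Set $T:=c'/\epsilon$ and $g_i':=\bar g_i+k_i(T)$. By Proposition~\ref{prop_flow}, we can fix $c'=c'(n)$ and then $\epsilon_0$ so that $g_i'$ satisfies the curvature hypothesis of Proposition~\ref{prop_rigid} and $|g_i'-g_i|\leq\frac1{100}$. Below, balls and the volumes $V_i$ refer to $g_i'$.

By \eqref{eq_flow_L2}, we may take $\cE=e^{-T}(V_1+V_2)$ in Proposition~\ref{prop_rigid}. For small $\epsilon_0$, it gives $V_2\leq2V_1$. It also gives a map $f$ for which
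$$Z_0:=\Big\{x:\sup_{B(x,2)}|f^*g_2'-g_1'|>\epsilon\Big\}$$
has volume at most $C\epsilon^{-n-2}e^{-T}V_1\leq Ce^{-T/2}V_1$.

Let $2\leq t\leq T$. Apply interior estimates to the linear equation \eqref{eq_kdot}, use \eqref{eq_fubini} and \eqref{eq_flow_L2}, and integrate in time. This yields
$$\int_{M_i}\sup_{B(x,3)}|k_i(T)-k_i(t)|^2\,dx\leq C\epsilon^2e^{-2t}V_i.$$
On the other hand, $|\bar g_i+k_i(t)-g_i|\leq C\epsilon t$ everywhere. Thus, for a suitable $C_1=C_1(n)$, the sets
$$Z_i:=\Big\{x\in M_i:\sup_{B(x,3)}|g_i'-g_i|>C_1\epsilon t\Big\},\qquad i=1,2,$$
have volume at most $Ce^{-2t}V_1$. Since $f$ is surjective and $\int|\Jac f|\leq V_2+C\cE$, the area formula gives
$$\vol(f^{-1}(Z_2)\setminus Z_0)\leq C\int_{Z_2}\#f^{-1}(y)\,dy\leq C(\vol(Z_2)+\cE).$$

If $x\notin Z_0\cup Z_1\cup f^{-1}(Z_2)$, then $f$ maps $B(x,2)$ into $B(f(x),3)$. On $B(x,2)$, each term of
$$f^*g_2-g_1=f^*(g_2-g_2')+(f^*g_2'-g_1')+(g_1'-g_1)$$
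is therefore $O(\epsilon t)$. We conclude that
$$\vol\{\dis_f>C_2\epsilon t\}\leq Ce^{-t/2}V_1,\qquad2\leq t\leq T,$$
for some $C_2=C_2(n)$. This is the desired estimate for $2C_2\epsilon\leq\lambda\leq C_2c'$. After increasing $C$, it is trivial for smaller $\lambda$ and follows by monotonicity for larger $\lambda\leq1$. \qed

\subsection{Proof of Theorem~\ref{thm_diffeo}}
We use a polynomial bound for the injectivity radius. Bounds of this kind go back to \cite{Gromov} and \cite{BS}, and a proof is given in Appendix~\ref{app_lemmas}.

\begin{Lemma}\label{lem_systole}
In a closed $\frac12$-pinched manifold of dimension $n\geq4$ and volume $V$, every unit ball has volume at least $c(2+V)^{-C}$.
\end{Lemma}

Let $f$ be given by Theorem~\ref{thm_main}, and set $\lambda:=A\epsilon\log(2+V)$. Choose $A=A(n)$ large, and then the constant $c$ of Theorem~\ref{thm_diffeo} so small that $\epsilon\leq\epsilon_0$ and $\lambda\leq\frac12$. The set $\{\dis_f>\lambda\}$ has volume at most $CV(2+V)^{-A/C}$, which is less than the volume of any unit ball. If $|f^*g_2-g_1|>\lambda$ at some point, this set would contain the unit ball about that point. Hence $|f^*g_2-g_1|\leq\lambda$ everywhere. It follows that $f$ is a covering map. Being a homotopy equivalence, it is a diffeomorphism. \qed

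\section{Proof of Theorem~\ref{thm_sharp}}\label{sec_sharp}
Let $\Gamma$ be the group of matrices over $\mathbb Z[\sqrt2]$ in the identity component of the orthogonal group of $x_1^2+\dots+x_n^2-\sqrt2x_{n+1}^2$. It is a cocompact lattice. By a theorem of Sullivan (see \cite{FJ}), it has a torsion-free subgroup $\Gamma'$ of finite index with stably parallelizable quotient. Let $\Gamma(j)$ be the principal congruence subgroup of level $j$, and set $M_j:=\mathbb H^n/(\Gamma'\cap\Gamma(j))$. We consider only large $j$, so that $V_j\leq j^C$.

If $\gamma\in\Gamma(j)$, each entry of $\gamma-\mathrm{Id}$ lies in $j\mathbb Z[\sqrt2]$ and has bounded Galois conjugate. It is therefore either zero or at least $cj^2$ in absolute value. Since $\Gamma(j)$ is normal in $\Gamma$, the injectivity radius of $M_j$ is at least $\log j-C$.

\smallskip
(1) The geodesic $A=\{x_1=\dots=x_{n-1}=0\}$ projects to a closed geodesic, because the form $x_n^2-\sqrt2x_{n+1}^2$ is anisotropic. Suppose that $\gamma\in\Gamma(j)$ and $d(A,\gamma A)\leq\log j$. For $i\leq n-1$, the hyperplanes $e_i^\perp$ and $\gamma e_i^\perp$ are then within distance $\log j$, so $|\gamma_{ii}|\leq j$. This forces $\gamma_{ii}=1$. Since the conjugate form is positive definite, $\gamma e_i=e_i$. Thus the closed geodesic has trivial holonomy and an embedded tube of radius $R=\frac12\log j\geq c\log V_j$.

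On this tube, set
$$g_j':=dr^2+\sinh^2r\,g_{S^{n-2}}+e^{2\phi(r)}\cosh^2r\,ds^2,\qquad\phi(r):=c\epsilon R\,\chi(r/R),$$
where $\chi$ is a fixed cutoff equal to $1$ on $[0,\frac13]$ and to $0$ on $[\frac23,1]$. The warped product formulas give $|K+1|\leq C(|\phi'|+|\phi''|)\leq\epsilon$ for small $c$. The core is still a geodesic, hence is shortest in its free homotopy class, and its length has been multiplied by $e^{c\epsilon R}$. Every map homotopic to the identity must stretch some vector by at least this factor.

\smallskip
(2) Write an exotic sphere as $\Sigma=D^n\cup_\phi D^n$. Farrell and Jones \cite{FJ} proved that, for a closed stably parallelizable hyperbolic manifold $M$ of dimension at least five, $M\#\Sigma$ is homeomorphic but not diffeomorphic to $M$. Fix a smooth path $\gamma_s$, $1\leq s\leq2$, from the round metric on $S^{n-1}$ to its pullback by $\phi$, constant near the endpoints. Let $R=\frac13\log j$. In an embedded ball of $M_j$, replace the annulus $\{R\leq r\leq2R\}$ by one with the metric $dr^2+\sinh^2r\,\gamma_{r/R}$, attached by $\phi$ at the outer boundary. This gives a metric on $M_j\#\Sigma$ with $|K+1|\leq C/R\leq C/\log V_j$. \qed

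\appendix
\section{Proofs of Lemmas~\ref{lem_distance}, \ref{lem_kernel}, and \ref{lem_systole}}\label{app_lemmas}

\begin{proof}[Proof of Lemma~\ref{lem_distance}]
Let $S=\nabla^2r-(g-dr^2)$. Comparison gives $S\geq-C\delta$ and $|S|\leq C(\delta+e^{-r})$. The Riccati equation reads
$$\nabla_{\partial_r}S+2S+S^2=(Rm-Rm_{-1})*\partial_r*\partial_r.$$
Differentiate it $j$ times and commute derivatives. At top order, the commutators add the action of $\nabla^2r\geq0$ on each new index. By induction on $j$,
$$\partial_r|\nabla^jS|\leq-|\nabla^jS|+C\delta+C\sum_{l<j}|\nabla^lS|.$$
All these derivatives are bounded at $r=1$, so the estimates for $S$ follow.

Next, $\phi=\log\Theta(z,\cdot)-mr$ satisfies $\partial_r\phi=\tr S$. The purely radial component of $\nabla^j\phi$ is $\partial_r^{j-1}\tr S$. On the orthogonal complement of this component, the action of $\nabla^2r$ is bounded below by $\frac34$. The same induction proves the estimates for $d\phi$.
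\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_kernel}]
The $L^2$ bound follows from \eqref{eq_gap}. The kernel is invariant under rotations about $o$. Hence $|K_t|$ is radial, and $|D^\top K_t|\leq C|K_t|/\sinh r$. In tangential directions, $\nabla_i=D_i+\coth r\,\mathcal A_i$, where $\mathcal A_i$ is the algebraic operator given by \eqref{eq_model}. The quadratic form
$$\sum_i|\mathcal A_ih|^2-2|h|^2+2(\tr h)^2$$
has eigenvalue $0$ on the component $u$, eigenvalue $n$ on $v$, and eigenvalue $2m$ on $(w,s)$. It is therefore nonnegative. By \eqref{eq_L} and Kato's inequality in the radial direction,
$$(\partial_t-\Delta)|K_t|\leq Ce^{-r}|K_t|$$
for $r\geq1$. For $r\leq1$, the usual Kato inequality gives the same bound. Since $e^{-nr}\in L^2(\mathbb H^n)$, H\"older's inequality yields
$$\frac d{dt}\Vert K_t\Vert_{L^1}\leq C\Vert K_t\Vert_{L^1}^{1-1/n}\Vert K_t\Vert_{L^2}^{1/n}.$$
The last factor is integrable on $[1,\infty)$, which proves the $L^1$ bound.
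\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_systole}]
It suffices to bound the length $\ell$ of a shortest closed geodesic from below, and we may assume that $\ell$ is small. Let $\gamma$ generate the stabilizer of a lift $A$ of this geodesic. Let $\mu\leq1$ be less than a third of the Margulis constant, and set
$$U:=\{x:d(x,\gamma^jx)<\mu\text{ for some }j\neq0\}.$$
Given $N$, the pigeonhole principle in $O(n-1)$ gives $1\leq j\leq(CN)^{n^2}$ such that the holonomy of $\gamma^j$ is within $1/N$ of the identity. This element moves points within distance $R$ of $A$ by at most $Ce^{2R}(j\ell+1/N)$. Hence $U$ contains the tube of radius $R=c\log(1/\ell)$.

Since $n-1\geq3$, the holonomy of $\gamma$ preserves a proper nonzero subspace of the normal space. Extend it by parallel transport along $A$, and let $\vartheta(x)\in[0,\pi/2]$ be its angle with the normal geodesic to $x$. The function $\vartheta$ is $\gamma$-invariant. By Jacobi field comparison, it is locally $Ce^{-R/2}$-Lipschitz outside the tube of radius $R-1$. Every normal ray meets $\partial U$, so there are at least $ce^{R/2}$ points of $\partial U$ whose $\langle\gamma\rangle$-orbits are pairwise at distance at least $1$. By the Margulis lemma, the balls of radius $\mu/2$ about these points project to disjoint embedded balls. Thus $V\geq ce^{R/2}$, that is, $\ell\geq cV^{-C}$.
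\end{proof}

\section{A priori weighted bounds}\label{app_weighted}
The $L^2$ part of the next estimate uses the exponential weight technique of Tian, as developed in \cite[Section 3.2]{HJ} and \cite[Appendix B]{JVP}. We add an $L^1$ bound for the trace.

\begin{Prop}\label{prop_weighted}
There exist $\sigma,\eta_1,C>0$ with the following property. Let $(M,g)$ have finite volume and be $\eta_1$-hyperbolic to order $20$. Suppose that $\Vert h\Vert_{C^2}\leq\eta_1$ and $\cB h=0$. Let $\omega=e^{\sigma\phi}$, where $\phi$ is bounded and $1$-Lipschitz. Then
$$\int_M\omega\big(|h|^2+|\nabla h|^2+|\tr h|\big)\leq C\int_M\omega\,|E(g+h)-E(g)|.$$
\end{Prop}

\begin{proof}
Write $\mathsf e=|E(g+h)-E(g)|$. Averaging $\phi$ over unit balls in the universal cover changes $\omega$ by a bounded factor. We may therefore assume that $|\nabla\omega|+|\Delta\omega|\leq C\sigma\omega$. Pair \eqref{eq_expansion} with $\omega h$, and use
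$$\int\omega\langle Lh,h\rangle=\int\langle L(\sqrt\omega h),\sqrt\omega h\rangle-\int|\nabla\sqrt\omega|^2|h|^2.$$
After one integration by parts, the terms $Q_0$ and $Q_1$ contribute at most $C\eta_1\int\omega(|h|^2+|\nabla h|^2)$. For small $\sigma$ and $\eta_1$, \eqref{eq_gap} gives
$$\int\omega(|h|^2+|\nabla h|^2)\leq C\int\omega\,\mathsf e.$$

To bound the trace, let $\chi\in C_c^\infty(M)$ satisfy $|\chi|\leq\omega$, and let $\upsilon$ be the bounded solution of $(2m-\Delta)\upsilon=\chi$. Since $(2m-\Delta)\omega\geq\omega$, the maximum principle gives $|\upsilon|\leq\omega$, and local estimates give $|\nabla\upsilon|\leq C\omega$. Taking the trace of \eqref{eq_expansion}, we obtain
$$\int\chi\tr h=\int\upsilon\,(2m-\Delta)\tr h\leq C\int\omega\big(\mathsf e+|Q_0|+|Q_1|\big)\leq C\int\omega\,\mathsf e.$$
Taking the supremum over $\chi$ completes the proof.
\end{proof}

\end{document}
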